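\documentclass[10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\indc}{\mathbf{1}}
\DeclareMathOperator{\var}{Var}
\DeclareMathOperator{\cov}{Cov}
\DeclareMathOperator{\ent}{ent}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{Tr}

\title{Upper bounds on the fluctuations of $\nabla\phi$-interface models\\ with an arbitrary convex or even potential}
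\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the conjecture of Brascamp, Lieb and Lebowitz that a $\nabla\phi$-interface fluctuates no more than a multiple of the Gaussian free field. We prove it on the torus for every convex potential, with no assumption of smoothness, symmetry or strict convexity, and with hard-core constraints allowed. The variance of the height is at most $C\ln N$ in two dimensions and is bounded in dimension $d\geq3$. For every even potential whose Boltzmann weight is bounded and has a second moment, we prove the corresponding bounds with a vanishing mass as the infrared cutoff, and we construct a translation-invariant Gibbs measure in every dimension $d\geq3$. This second result also covers integer heights. An example shows that the conjecture can fail for a hard-core potential which is neither convex nor even.

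The convex case combines Bochner's identity and a local surgery with the recent solution of the Kannan--Lov\'asz--Simonovits conjecture. The even case rests on an infrared bound which does not use Gaussian domination.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $d\geq2$ and $N\geq3$, and let $\T_N:=(\Z/N\Z)^d$. Edges are oriented in the positive coordinate directions, and $\nabla\phi(e):=\phi(y)-\phi(x)$ for $e=(x,y)$. The random surface with potential $V:\R\to(-\infty,\infty]$ is the probability measure
\begin{equation}\label{eq:model}
\mu_N(d\phi)\propto\exp\Big(-\sum_e V(\nabla\phi(e))\Big)\,d\phi
\end{equation}
on the functions $\phi:\T_N\to\R$ with zero sum. For a finite set $\Lambda\subset\Z^d$, we write $\mu_\Lambda$ for the same measure on the functions vanishing outside $\Lambda$, the sum being over the edges which meet $\Lambda$.

When $V$ is quadratic, the variance of $\phi(0)$ is of order $\ln N$ for $d=2$ and is bounded for $d\geq3$. Brascamp, Lieb and Lebowitz~\cite{BLL} obtained these upper bounds for uniformly convex potentials, and conjectured that integrability of $e^{-pV}$ for all $p>0$ should suffice (see also~\cite[Open Problem 1]{Vel}). Outside perturbative regimes, the most general results concern:
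\begin{itemize}
\item even convex potentials with $V''>0$ almost everywhere, by Magazinov and Peled~\cite{MaP};
\item convex $C^2$ potentials with $V''(x)\asymp|x|^{r-2}$ at infinity for some $r>2$, by Dario~\cite[Theorem 1.2]{Dar};
\item even potentials with $V'(x)\geq\min(\eps x,(1+\eps)/x)$ for $x>0$, by Sellke~\cite{Sel};
\item even potentials with $V'(x)\geq\eps x$ for $x>0$, for which Buchholz, Cotar and Schweiger~\cite{BCS} prove a Brascamp--Lieb inequality and, under bounds on $V''$, a Gaussian scaling limit.
\end{itemize}
These classes leave out convex potentials as simple as $(|x|-1)_+$ and the hammock potential, which is $0$ on $[-1,1]$ and $+\infty$ elsewhere. They also contain no double-well potential. Our first theorem treats the whole convex class.

\begin{assumption}\label{ass:convex}
The potential $V:\R\to(-\infty,\infty]$ is convex, finite near $0$, and tends to $+\infty$ at $\pm\infty$.
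\end{assumption}

Let $G_N$ be the inverse of $-\Delta$ on functions with zero sum, and let $G_\Lambda$ be the Dirichlet Green function. Functions of a surface on the torus are extended so as to be invariant under the addition of constants.

\begin{theorem}[Convex potentials]\label{thm:convex}
Under Assumption~\ref{ass:convex}, there exists $C:=C(d,V)<\infty$ such that, for every $N\geq3$ and every Lipschitz function $F$,
\begin{equation}\label{eq:BL}
\var_{\mu_N}[F]\leq C\,\E_{\mu_N}\Big[\sum_{x,y}G_N(x,y)\,\partial_{\phi(x)}F\,\partial_{\phi(y)}F\Big].
\end{equation}
In particular,
\[
\var_{\mu_N}[\phi(0)]\leq\begin{cases}C\ln N&\text{if }d=2,\\ C&\text{if }d\geq3.\end{cases}
\]
If $V$ is also even, then \eqref{eq:BL} holds with $(\mu_\Lambda,G_\Lambda)$ in place of $(\mu_N,G_N)$, for every finite $\Lambda\subset\Z^d$.
\end{theorem}

The second theorem makes no assumption on the shape of an even potential. The heights take values in $\K=\R$ or $\K=\Z$, and $dx$ denotes the Lebesgue or the counting measure.

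\begin{assumption}\label{ass:even}
The potential $V:\K\to(-\infty,\infty]$ is measurable, even and bounded from below, and $0<\int_\K(1+x^2)e^{-V(x)}dx<\infty$.
\end{assumption}

For $m\in(0,1]$, we define a measure on $\K^{\T_N}$ by
\[
\mu_{N,m}(d\phi):=\frac1{Z_{N,m}}\exp\Big(-\sum_eV(\nabla\phi(e))-m^2\sum_x\phi(x)^2\Big)d\phi .
\]

\begin{theorem}[Even potentials]\label{thm:even}
Under Assumption~\ref{ass:even}, there exists $C:=C(d,V)<\infty$ such that, for every $m\in(0,1]$,
\begin{equation}\label{eq:massive}
\limsup_{N\to\infty,\ N\text{ even}}\var_{\mu_{N,m}}[\phi(0)]\leq\begin{cases}C\ln(2/m)&\text{if }d=2,\\ C&\text{if }d\geq3.\end{cases}
\end{equation}
The restriction to even $N$ can be dropped if $V$ is bounded near $0$. If $d\geq3$, the massless model has a translation-invariant Gibbs measure on $\K^{\Z^d}$ with $\E[\phi(0)^2]<\infty$.
\end{theorem}

Some hypothesis such as convexity or evenness is needed.

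\begin{theorem}[A counterexample]\label{thm:counter}
There exist $\eps,c>0$, depending only on $d$, such that the potential defined by
\[
e^{-V(x)}=\indc_{\{|x+1|\leq1/5\}}+\eps^{-1/d}\,\indc_{\{|x-1|\leq\eps/5\}}
\]
satisfies $\var_{\mu_N}[\phi(0)]\geq c\,(N/\ln N)^2$ for all large even $N$.
\end{theorem}

\begin{remark}
Theorem~\ref{thm:convex} contains~\cite[Theorem 1.2]{Dar}. It shows that a uniformly chosen real-valued Lipschitz function on $\Z^d$ is localized for every $d\geq3$. In two dimensions, the logarithm matches the lower bounds of~\cite{BLL,MiP}.
\end{remark}

\begin{remark}
If $V$ is even, bounded from below and eventually monotone, the integrability condition of~\cite{BLL} forces $V(x)/\ln|x|\to\infty$, so the moment in Assumption~\ref{ass:even} is finite. Taking $\K=\Z$ and $e^{-V}=\indc_{\{-1,1\}}$ in Theorem~\ref{thm:even} gives a Gibbs measure for uniform graph homomorphisms $\Z^d\to\Z$ in every dimension $d\geq3$. To our knowledge this was available only in high dimension~\cite{Pel}.
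\end{remark}

\subsection{Outline of the proof}

\subsubsection{Convex potentials}
Let $\kappa$ be the best constant in \eqref{eq:BL} for linear $F$. By Bochner's identity, a bound on $\kappa$ follows if, for each edge $e$, the quantity $(\E g)^2$ is controlled by $\E[V''(\nabla\phi(e))g^2]$ and the Dirichlet energy of $g$. With probability $1-\eps$, the surface can be flattened in a bounded box around $e$. Its gradient at $e$ can then be moved to a place where $V$ is curved, which gives the required control on this event. On the complement we use the Kannan--Lov\'asz--Simonovits (KLS) inequality, at a cost $C\eps\kappa$. The resulting inequality $\kappa\leq C_\eps+C\eps\kappa$ closes for small $\eps$.

\subsubsection{Even potentials}
Suppose that the layers of a field in some direction form a Markov chain, and that its law is invariant under the reflection in a layer. Its spectral measure then satisfies a Harnack inequality along that direction. Chaining these inequalities along axial and diagonal directions gives an infrared bound.

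The torus does not provide reflection positivity in all these directions at once, and the model may have several phases. We therefore use the variational principle. Replacing an equilibrium state by the Markov chain with the same two-layer marginals produces another equilibrium state. If weakly coupled auxiliary Gaussian fields are added first, this replacement preserves the spectral measure in the limit of zero coupling, away from an explicit exceptional set. A single spectral measure then satisfies all the Harnack inequalities.

\subsection{Discussion and background}

\subsubsection{Random surfaces}
Dario~\cite{Dar} shows that the Langevin dynamic does not stay long in the region where $V''$ vanishes, and combines this with the heat kernel bounds of Mourrat and Otto~\cite{MO}. Proposition~\ref{prop:local} is a static counterpart of that idea. Our use of Bochner's identity is the dual form of the Helffer--Sj\"ostrand representation~\cite{HS}, as in~\cite{CFM}. The KLS inequality is a recent theorem of Bizeul, Klartag and Lehec~\cite{BKL}, who build on work of Song and Zhang; see also~\cite{BaK}.

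For the hammock potential on the planar triangular lattice, convergence to the Gaussian free field is the subject of~\cite{OAI}. For integer heights, localization with a slope is proved in~\cite{AGP} under a low-temperature hypothesis. Theorem~\ref{thm:counter} uses the competition between a stiff and a soft well which Biskup and Koteck\'y~\cite{BK} employed to produce phase coexistence.

\subsubsection{Infrared bounds}
The classical infrared bound~\cite{FSS} comes from Gaussian domination and needs an interaction of a special form. It was applied to $V(x)=|x|$ in~\cite{BFL}. Spectral representations in axial and diagonal directions were combined by Aizenman and Duminil-Copin~\cite{ADC} in their sliding-scale infrared bound for ferromagnets, and Lemma~\ref{lem:harnack} is a variant of their monotonicity argument. The same mirrors are used in~\cite{Qiu} to study rotational invariance. The observation that Markov extensions preserve equilibrium goes back at least to~\cite{GKS}. Chessboard estimates were used to control gradients in~\cite{MiP,MaP}.

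\subsection{Further comments and perspective}
For non-convex even potentials, Theorem~\ref{thm:even} establishes the conjecture in the sense of Gibbs measures, and with the volume sent to infinity before the mass is removed. We do not prove the bound for the massless finite-volume measure $\mu_N$ in this generality. Our argument works with specific free energies, and so does not see effects of surface order. We also do not know whether a counterexample as in Theorem~\ref{thm:counter} exists with a finite potential.

\subsection{Organization of the paper}
Section~\ref{sec:prelim} lists the tools that we quote. Sections~\ref{sec:convex}, \ref{sec:even} and~\ref{sec:counter} prove the three theorems and are independent of one another. The KLS inequality is used only in Section~\ref{sec:convex}.

\subsection{Convention for constants}
Unless stated otherwise, $c,C\in(0,\infty)$ depend only on $d$ and $V$ and may change between occurrences.

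\section{Notation and preliminary results}\label{sec:prelim}

\subsection{General notation}
We write $B_r:=\{-r,\dots,r\}^d$ and $\nabla_i\phi(x):=\phi(x+e_i)-\phi(x)$. The symbol of $-\Delta$ is $\lambda(k):=\sum_i2(1-\cos k_i)$, for $k$ in the dual torus $(\R/2\pi\Z)^d$, whose Haar probability measure is $dk$. The \emph{spectral measure} of a stationary square-integrable field $\phi$ is the measure $S$ with $\E[\phi(0)\phi(x)]=\int e^{ik\cdot x}S(dk)$.

\subsection{Log-concave measures}
Marginals of log-concave functions are log-concave (Pr\'ekopa), and a centered log-concave random variable $X$ satisfies $\P[X\leq0]\geq1/e$ (Gr\"unbaum).

\begin{theorem}[KLS inequality, {\cite[Theorem 1.1]{BKL}}]\label{thm:KLS}
There is a universal constant $C_{\rm KLS}\geq1$ such that every log-concave probability measure $\nu$ on a Euclidean space and every Lipschitz function $g$ satisfy
\[
\var_\nu[g]\leq C_{\rm KLS}\,\|\cov(\nu)\|_{\rm op}\,\E_\nu\big[\|Dg\|^2\big],
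\]
where $D$ is the Euclidean gradient.
\end{theorem}

Let $\nu\propto e^{-H}$ with $H$ smooth, and let $\mathcal LF:=\tr D^2F-\langle DH,DF\rangle$. For $F\in C_c^\infty$, Bochner's identity reads
\begin{equation}\label{eq:bochner}
\E_\nu[(\mathcal LF)^2]=\E_\nu\big[\|D^2F\|_{\rm HS}^2+\langle D^2H\,DF,DF\rangle\big].
\end{equation}
Moreover, $\{\mathcal LF:F\in C_c^\infty\}$ is dense in the mean-zero subspace of $L^2(\nu)$; see~\cite{CFM} or~\cite[Section 2]{BKL}.

\subsection{Specific entropy}\label{sec:entropy}
We refer to~\cite[Chapter 15]{Geo}. Consider a translation-invariant law $\mu$ of a field $\sigma:\Z^d\to\K\times\R^J$ with $\E|\sigma(0)|^2<\infty$. Let $\ent$ denote entropy with respect to the Lebesgue or counting measure, with Shannon's sign. The specific entropy
\[
s(\mu):=\lim_{\Lambda}|\Lambda|^{-1}\ent(\sigma|_\Lambda)=\inf_\Lambda|\Lambda|^{-1}\ent(\sigma|_\Lambda)\qquad(\Lambda\text{ a cube})
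\]
is affine in $\mu$. \emph{Local convergence} means convergence of the expectations of all bounded measurable local functions. For $a>0$, the functional $a\E|\sigma(0)|^2-s(\mu)$ is, up to an additive constant, the specific relative entropy with respect to a product measure. It is lower semicontinuous and has sequentially compact sublevel sets for local convergence.

Let $\prec$ be any translation-invariant total order on $\Z^d$, and write $\sigma=(\phi,\chi)$ with $\chi\in\R^J$. The chain rule and martingale convergence give
\begin{equation}\label{eq:past}
s(\sigma)=\ent\big(\sigma(0)\mid\sigma(x),\,x\prec0\big)=s(\phi)+\ent\big(\chi(0)\mid\phi,\ \chi(x),\,x\prec0\big).
\end{equation}
Consequently, if $h(\phi)$ is a square-integrable translation-covariant function of $\phi$, then
\begin{equation}\label{eq:shear}
s(\phi,\chi+h(\phi))=s(\phi,\chi)\leq s(\phi)+s(\chi).
\end{equation}

\subsection{The chessboard estimate}
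If $N$ and $V$ are even, then $\mu_{N,m}$, and the law of the gradient under $\mu_N$, are reflection positive through coordinate planes of sites. For each of the $N^d$ unit cubes $q$, let $F_q\geq0$ be a function of the gradients in $q$. Let $F_{q,q'}$ be its copy in the cube $q'$, obtained by successive reflections. Then~\cite{FILS,Bis}
\begin{equation}\label{eq:chess}
\E\Big[\prod_qF_q\Big]\leq\prod_q\E\Big[\prod_{q'}F_{q,q'}\Big]^{1/N^d}.
\end{equation}

\section{Fluctuation estimates for convex potentials}\label{sec:convex}

In this section $V$ satisfies Assumption~\ref{ass:convex}. We may assume that $V\geq0$, and we note that $V(x)\geq c|x|-C$. Let $I$ be the interior of $\{V<\infty\}$. We treat together the \emph{periodic case} $\mu_N$ and the \emph{Dirichlet case} $\mu_\Lambda$, in which $V$ is even.

Let $\mathcal H$ be the space of fields, taken modulo constants in the periodic case. We equip it with the scalar product $\langle\phi,\psi\rangle:=\sum_e\nabla\phi(e)\nabla\psi(e)$ and denote by $D$ the associated gradient. The sum in \eqref{eq:BL} is then $\|DF\|^2$, and
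\begin{equation}\label{eq:compare}
\sum_x(\partial_{\phi(x)}F)^2\leq4d\,\|DF\|^2.
\end{equation}

\subsection{Flattening the surface}

\begin{lemma}\label{lem:slope}
For every $\eta>0$, there is a compact interval $K\subset I$, depending only on $d,V,\eta$, such that for all $x$, $i$ and $R\geq1$,
\[
\P\big[R^{-1}(\phi(x+Re_i)-\phi(x))\notin K\big]\leq\eta .
\]
\end{lemma}

\begin{proof}
We first show that $\E|\nabla\phi(e)|\leq C$. In the periodic case, let $H$ be the Hamiltonian. Integration along a spanning tree gives $\int e^{-H/2}\leq C^{N^d}$, and restriction to a small cube gives $\int e^{-H}\geq c^{N^d}$. Jensen's inequality yields $\E H\leq2\ln\E e^{H/2}\leq CN^d$, and translation invariance gives the claim. In the Dirichlet case, the density of $\nabla\phi(e)$ is $e^{-V}$ times an even log-concave function. That function is nonincreasing in $|x|$, so $\E|\nabla\phi(e)|\leq\int|x|e^{-V}/\int e^{-V}$.

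Let $X$ be the variable in the statement. It takes values in $\overline I$ and satisfies $\E|X|\leq C$. It is centered, by translation invariance or by evenness, and it is log-concave or identically zero. If $\sup I=\infty$, Markov's inequality controls its upper tail. If $b:=\sup I<\infty$, log-concavity of the distribution function gives, for $\eta\in(0,1)$,
\[
\P[X\leq(1-\eta)b]\geq\P[X\leq0]^\eta\,\P[X\leq b]^{1-\eta}\geq e^{-\eta}.
\]
The lower tail is handled in the same way.
\end{proof}

\begin{lemma}\label{lem:flat}
Let $\eps>0$ and $\ell\geq1$. There are an integer $\rho>\ell$ and a compact interval $K\subset I$, depending only on $d,V,\eps,\ell$, such that the following holds with probability at least $1-\eps$ (provided $N>2\rho+1$ in the periodic case). For every $z_0\in B_\ell$ there exists $\phi':B_\rho\to\R$ such that
\begin{itemize}
\item $\phi'=\phi(z_0)$ on $B_\ell$ and on the set $\{\phi=\phi(z_0)\}$;
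\item $\phi'=\phi$ on $B_\rho\setminus B_{\rho-1}$;
\item $\nabla\phi'(e)\in K$ for every edge $e$ of $B_\rho$.
\end{itemize}
\end{lemma}

\begin{proof}
We make three successive choices using Lemma~\ref{lem:slope}. Each of the events below has probability at least $1-\eps/3$.
\begin{enumerate}
\item Choose $M\geq1$ such that the oscillation of $\phi$ on $B_\ell$ is at most $M$.
\item Choose $[-a_0,b_0]\subset I$ containing $0$ such that, for any given $R$, the $2d|B_\ell|$ slopes $\pm R^{-1}(\phi(y\pm Re_i)-\phi(y))$ with $y\in B_\ell$ lie in $[-a_0,b_0]$. Then fix $t>0$ with $[-a_0-t,b_0+t]\subset I$, and set $R:=\lceil M/t\rceil$ and $\rho:=\ell+R$.
\item Choose $K=[-a,b]\subset I$ containing $[-a_0-t,b_0+t]$ such that all gradients in $B_\rho$ lie in $K$.
\end{enumerate}
Suppose that the three events occur, and set
\[
U(z):=\sum_i\big(b\,(z_i-\ell)_++a\,(-z_i-\ell)_+\big).
\]
The functions $U(z)$ and $-U(-z)$ vanish on $B_\ell$ and have their gradients in $K$. Let $z\in B_\rho\setminus B_{\rho-1}$, and let $y$ be the closest point of $B_\ell$. Some shortest path from $y$ to $z$ begins with $R$ steps in a single direction. Summing along this path gives
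\[
-U(-z)+tR\leq\phi(z)-\phi(y)\leq U(z)-tR .
\]
Since $tR\geq M$, we have $-U(-z)\leq\phi(z)-\phi(z_0)\leq U(z)$. Maxima and minima preserve the property of having gradients in $K$. We can therefore take
\[
\phi'(z):=\phi(z_0)+\max\big(-U(-z),\min(\phi(z)-\phi(z_0),U(z))\big).\qedhere
\]
\end{proof}

\subsection{Regularization of the potential}
Convolve $x\mapsto\inf_y(V(y)+n(x-y)^2)$ with an even smooth probability density supported in $[-1/n,1/n]$, and add $x^2/n$. The resulting potential $V_n$ is smooth, nonnegative and convex, and it is even if $V$ is. It satisfies $V_n(x)\geq c|x|-C$ uniformly in $n$. It converges to $V$ locally uniformly on $I$, and to $+\infty$ outside $\overline I$. For fixed $N$ or $\Lambda$, the associated measure $\P_n$ thus converges to $\P$ in total variation, and its moments converge.

Fix $\delta>0$ with $[-3\delta,3\delta]\subset I$. The potential cannot be finite and affine on both $[-\delta,\infty)$ and $(-\infty,\delta]$. After replacing $\phi$ by $-\phi$ if necessary, we assume that it is not so on $[-\delta,\infty)$. There then exist $b_*>\delta$ and $c_*>0$ such that $V_n'(b_*)-V_n'(-\delta)\geq c_*$ for all large $n$, since otherwise the limit would be affine on every interval $[-\delta,b]$.

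Let $\tau_n$ be the smallest $t\geq\delta$ with $V_n'(t)-V_n'(-\delta)\geq c_*$, and let $J_n:=[-\delta,\tau_n]$. The derivative $V_n'$ is bounded on $J_n$ uniformly in $n$. Hence, for large $n$,
\begin{equation}\label{eq:tau}
\delta\leq\tau_n\leq b_*,\qquad V_n\leq C\text{ on }[-2\delta,\tau_n],\qquad\int_{J_n}V_n''\geq c_* .
\end{equation}
For $h\in C^1(J_n)$ we have $h(s)^2\leq2h(t)^2+2|J_n|\int_{J_n}(h')^2$. Averaging over $t$ with the weight $V_n''$ gives
\begin{equation}\label{eq:1d}
\int_{J_n}h^2\leq C\int_{J_n}\big((h')^2+V_n''h^2\big).
\end{equation}

\subsection{A local coercivity estimate}

\begin{proposition}\label{prop:local}
For every $\eps>0$ there are $C_\eps,N_\eps<\infty$, depending only on $d,V,\eps$, with the following property. Fix $N\geq N_\eps$ in the periodic case, or any $\Lambda$ in the Dirichlet case. For all large $n$ and every edge $e$ of the model, there is an event $A_e$ with $\P_n[A_e]\geq1-2\eps$ such that, for all $g\in C_c^\infty(\mathcal H)$,
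\[
\E_n[\indc_{A_e}g^2]\leq C_\eps\,\E_n\big[V_n''(\nabla\phi(e))\,g^2+\|Dg\|^2\big].
\]
\end{proposition}

\begin{proof}
Constants in this proof may depend on $\eps$.

\emph{Step 1: the periodic case.} We may take $e=(0,e_1)$. Set $r:=\lceil b_*/\delta\rceil+1$, $\ell:=r+1$ and
\[
\zeta(z):=\indc_{\{z_1\geq1\}}\big(1-|z-e_1|_1/r\big)_+ .
\]
This function is supported in $B_{\ell-1}$. It satisfies $\nabla\zeta(e)=1$, and $\nabla\zeta(e')\in[-1/r,1-1/r]$ for $e'\neq e$. It follows that
\begin{equation}\label{eq:room}
t\,\nabla\zeta(e')\in[-\delta,\tau_n-\delta/r]\qquad\text{for }t\in J_n,\ e'\neq e.
\end{equation}
Let $\rho$ and $K$ be given by Lemma~\ref{lem:flat}, and put $B:=B_{\rho-1}$. Let $A_e$ be the event that there is a field $\phi'$ which equals $\phi$ outside $B$, is constant on $B_\ell$, and has gradients in $K$ on the edges meeting $B$. This closed event depends only on the field outside $B$. It has $\P$-probability at least $1-\eps$, and hence $\P_n$-probability at least $1-2\eps$ for large $n$.

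Condition on the field outside $B$, assume that $A_e$ holds, and fix such a field $\phi'$. Let $\nu$ be the conditional law of $\psi:=\phi-\phi'\in\R^B$. Choose $\eta>0$ with $2\eta\leq\delta/r$ and $K+[-2\eta,2\eta]\subset I$, and define
\[
Q:=\big\{t\zeta+\xi:\ t\in J_n,\ \xi\in\R^B,\ \nabla\xi(e)=0,\ \|\xi\|_\infty\leq\eta\big\}.
\]
Let $\psi\in Q$. The gradient of $\phi'+\psi$ at $e$ equals $t$. By \eqref{eq:room}, its gradients on the other edges of $B_\ell$ lie in $[-2\delta,\tau_n]$. On the remaining edges meeting $B$, they lie in $K+[-2\eta,2\eta]$.

By \eqref{eq:tau}, the unnormalized density $\exp(-\sum_{e'\cap B\neq\emptyset}V_n(\nabla\phi(e')))$ is therefore at least $c$ on $Q$. It is at most $Ce^{-c|\psi|}$ on all of $\R^B$, and $\vol Q\geq c$. Thus the density of $\nu$ lies between $c$ and $C$ on $Q$, we have $\nu(Q)\geq c$, and $\nu$ has bounded covariance.

We now apply \eqref{eq:1d} on the segments of $Q$ parallel to $\zeta$, and Theorem~\ref{thm:KLS} to $\nu$. This gives
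\[
\int g^2d\nu\leq C\Big(\var_\nu[g]+\int_Qg^2d\nu\Big)\leq C\int\Big(V_n''(\nabla\phi(e))g^2+\sum_{x\in B}(\partial_{\phi(x)}g)^2\Big)d\nu .
\]
Integrating over $A_e$ and using \eqref{eq:compare} proves the estimate.

\emph{Step 2: the Dirichlet case.} After a translation, $e$ has endpoints $0\in\Lambda$ and $y$. Since $V_n$ is even, it is bounded on $[-\tau_n,\tau_n]$. We take $\ell=r=2$ and
\[
\pm\zeta:=\begin{cases}\frac12(\indc_{\{0\}}-\indc_{\{y\}})&\text{if }y\in\Lambda,\\[2pt] \indc_{\{0\}}+\frac12\sum_{z\sim0,\,z\in\Lambda}\indc_{\{z\}}&\text{if }y\notin\Lambda,\end{cases}
\]
with the sign for which $\nabla\zeta(e)=1$. Every other edge $e'$ either satisfies $|\nabla\zeta(e')|\leq\frac12$, or satisfies $|\nabla\phi(e')|=|\nabla\phi(e)|$ for all $\phi\in\mathcal H$. So on $Q$ the gradients in $B_2$ lie in $[-\tau_n,\tau_n]$, which replaces \eqref{eq:room}.

Let $\rho_1$ be the radius given by Lemma~\ref{lem:flat} for $\ell=2$. If $B_{\rho_1}\subset\Lambda$, we take $B:=B_{\rho_1-1}$. Otherwise, we apply the lemma with $\rho_1$ in place of $\ell$ and with $z_0\in B_{\rho_1}\setminus\Lambda$. This gives a radius $\rho_2$ and a field $\phi'$ which still vanishes outside $\Lambda$, and we take $B:=\Lambda\cap B_{\rho_2-1}$. In both cases the rest of Step 1 applies unchanged.
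\end{proof}

\subsection{Proof of Theorem~\ref{thm:convex}}

Fix $\eps:=1/(32C_{\rm KLS})$. The finitely many tori with $N<N_\eps$ are covered by Theorem~\ref{thm:KLS} after increasing $C$. In the other cases, take $n$ large and let $\kappa$ be the operator norm of the covariance of $\P_n$ on the Euclidean space $\mathcal H$.

For $g\in C_c^\infty(\mathcal H)$, we have $\P_n[A_e]\,\E_ng=\E_n[\indc_{A_e}g]-\cov_n(\indc_{A_e},g)$. Using $\P_n[A_e]\geq\frac12$, then Proposition~\ref{prop:local} and Theorem~\ref{thm:KLS}, we obtain
\begin{align*}
(\E_ng)^2&\leq8\,\E_n[\indc_{A_e}g^2]+16\eps\var_n[g]\\
&\leq\big(8C_\eps+\kappa/2\big)\,\E_n\big[V_n''(\nabla\phi(e))g^2+\|Dg\|^2\big].
\end{align*}
Let $F\in C_c^\infty(\mathcal H)$. Its gradient $DF$ is a field, and we apply the last inequality to $g_e:=\nabla(DF)(e)$. By the definition of the scalar product,
\[
\sum_e(\E_ng_e)^2=\|\E_nDF\|^2,\qquad\sum_e\|Dg_e\|^2=\|D^2F\|_{\rm HS}^2 .
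\]
Moreover, $\sum_eV_n''(\nabla\phi(e))g_e^2$ is the Hessian of the Hamiltonian evaluated at $DF$. Summing over $e$ and using \eqref{eq:bochner} gives
\[
\|\E_nDF\|^2\leq(8C_\eps+\kappa/2)\,\E_n[(\mathcal LF)^2].
\]
Let $v\in\mathcal H$ be a unit vector and $f:=\langle v,\phi-\E_n\phi\rangle$. Integration by parts gives $\E_n[f\mathcal LF]=-\langle v,\E_nDF\rangle$. Since the functions $\mathcal LF$ are dense among mean-zero functions, it follows that $\E_nf^2\leq8C_\eps+\kappa/2$. Taking the supremum over $v$ yields $\kappa\leq16C_\eps$.

This bound passes to the limit $n\to\infty$, and Theorem~\ref{thm:KLS} then gives \eqref{eq:BL}. Finally, $G_N(0,0)$ is at most $C\ln N$ for $d=2$ and at most $C$ for $d\geq3$.\qed

\section{An infrared bound for even potentials}\label{sec:even}

In this section $V$ satisfies Assumption~\ref{ass:even}, and we normalize it so that $V\geq0$. Constants do not depend on $m$. We call $N$ \emph{admissible} if $N$ is even or if $V$ is bounded near $0$.

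\subsection{Preliminaries}
For a translation-invariant law $\mu$ on $\K^{\Z^d}$ with a finite second moment, define the free energy
\[
f(\mu):=\E_\mu\Big[\sum_iV(\nabla_i\phi(0))+m^2\phi(0)^2\Big]-s(\mu),\qquad f^*:=\inf_\mu f(\mu).
\]
Its minimizers are called \emph{equilibrium states}. The functional $f$ is a sum of three lower semicontinuous terms bounded from below:
\begin{equation}\label{eq:three}
\sum_i\E V(\nabla_i\phi(0)),\qquad\frac{m^2}2\E\phi(0)^2,\qquad\frac{m^2}2\E\phi(0)^2-s(\mu).
\end{equation}
Hence every minimizing sequence has a subsequence which converges locally to an equilibrium state, with convergence of each of the three terms. Along it $\phi(0)^2$ is uniformly integrable, so the spectral measures converge weakly.

Let $\Lambda_n:=\{0,\dots,n\}^d$, and let $Z_{\Lambda_n}$ be the partition function of the massive model on $\Lambda_n$ with free boundary conditions.

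\begin{lemma}\label{lem:pressure}
\begin{enumerate}
\item[(i)] We have $f^*\leq C$, and $Z_{N,m}\geq e^{-CN^d}$ for even $N$.
\item[(ii)] For any sequence of admissible $N\to\infty$, a subsequence of $\mu_{N,m}$ converges locally to an equilibrium state, with convergence of $\E\phi(0)^2$.
\item[(iii)] We have $\ln Z_{\Lambda_n}\leq-|\Lambda_n|f^*+Cn^{d-1}/m$.
\end{enumerate}
\end{lemma}

\begin{proof}
For a measure $\gamma$ on $\K$ of mass at most one and a finite graph $G$, put $Y(G):=\int\prod_ee^{-V(\nabla\phi(e))}\,d\gamma^{\otimes G}$. Let $w\leq1$ denote this integrand, and consider the symmetric kernel
\[
T(\xi,\eta):=w(\xi)^{1/2}\prod_{x\in G}e^{-V(\xi_x-\eta_x)}\,w(\eta)^{1/2}
\]
on $L^2(\gamma^{\otimes G})$. Write $C_N$ for the cycle and $P_n$ for the path with $n$ edges. For Cartesian products with $G$ we have $Y(P_n\times G)=\langle w^{1/2},T^nw^{1/2}\rangle\leq\|T\|^n$, and $Y(C_N\times G)=\tr T^N\geq\|T\|^N$ when $N$ is even. Applying this in each direction gives
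\begin{equation}\label{eq:transfer}
Y(\T_N)^{1/N^d}\geq Y(\Lambda_n)^{1/n^d}\qquad(N\text{ even},\ n\geq1).
\end{equation}

\emph{Step 1: a lower bound uniform in $m$.} Take $\gamma$ uniform on $\K\cap[-M,M]$, with $M\geq1$ so large that $c_0:=\iint e^{-V(x-y)}\gamma(dx)\gamma(dy)>0$. The cube $\Lambda_1$ is a subgraph of the complete bipartite graph with $2^{d-1}$ vertices on each side. Two applications of Jensen's inequality give $Y(\Lambda_1)\geq c_0^{4^{d-1}}$. By \eqref{eq:transfer}, $Z_{N,m}\geq e^{-CN^d}$ for even $N$.

\emph{Step 2: limits of periodic measures.} The quantity $-N^{-d}\ln Z_{N,m}$ is the sum of the torus analogues of the terms in \eqref{eq:three}. Relative entropy with respect to a product measure is superadditive over disjoint cubes. Hence, along any sequence for which this quantity is bounded above, a subsequence of $\mu_{N,m}$ converges locally to a translation-invariant law $\mu$. Each term is lower semicontinuous in this limit, so
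\begin{equation}\label{eq:liminf}
f^*\leq f(\mu)\leq\liminf\big(-N^{-d}\ln Z_{N,m}\big).
\end{equation}
Together with Step 1, this proves (i).

\emph{Step 3: the matching bound for even $N$.} Take $\gamma(dx):=z^{-1}e^{-m^2x^2}dx$, where $z\leq C/m$ is the normalizing constant. Testing the Gibbs variational principle in $\Lambda_n$ with an equilibrium state gives $\ln Z_{\Lambda_n}\geq-|\Lambda_n|f^*$. Letting $n\to\infty$ in \eqref{eq:transfer} yields $N^{-d}\ln Z_{N,m}\geq-f^*$. So equality holds in \eqref{eq:liminf}, and each of the three terms converges. This is (ii) for even $N$. Letting instead $N\to\infty$ in \eqref{eq:transfer} gives
\[
\ln Z_{\Lambda_n}\leq-|\Lambda_n|f^*+(|\Lambda_n|-n^d)(f^*+\ln z),
\]
which implies (iii).

\emph{Step 4: odd $N$.} Let $N=2n+1$, and suppose that $V\leq C$ on $\K\cap[-\delta,\delta]$. We restrict $\gamma$ to $[-N^d,N^d]$. For fixed $m$ and large $N$, this changes $Y(\Lambda_n)$ by a factor of at most $2$, since the lost mass is at most $e^{-c(m)N^{2d}}$. With $u(\xi,\eta):=T^n(\xi,\eta)w(\eta)^{1/2}$, we have
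\[
Y(C_N\times G)=\iiint u(\xi,\eta)\prod_{x\in G}e^{-V(\eta_x-\eta'_x)}\,u(\xi,\eta').
\]
Partition the range of $\eta$ into at most $(CN^d)^{|G|}$ cubes of side $\delta$, and keep only the pairs $\eta,\eta'$ in a common cube. The Cauchy--Schwarz inequality gives $Y(C_N\times G)\geq(CN^d)^{-|G|}\,Y(P_n\times G)^2$. Iterating over the directions, we obtain
\[
Y(\T_N)\geq e^{-CN^{d-1}\ln N}\,Y(\Lambda_n)^{2^d}.
\]
Hence $\liminf N^{-d}\ln Z_{N,m}\geq-f^*$, and we conclude as in Step 3.
\end{proof}

\begin{lemma}\label{lem:apriori}
Every equilibrium state $\mu$, with spectral measure $S$, satisfies
\[
\sum_i\E_\mu[(\nabla_i\phi(0))^2]\leq C\qquad\text{and}\qquad S\big(\{|k|_\infty\leq m^3/3\}\big)\leq C .
\]
\end{lemma}

\begin{proof}
For $R\geq1$, let $V_R(x):=V(x)+1-\min(x^2/R,1)$, so that $V\leq V_R\leq V+1$. Let $\mu_R$ be an equilibrium state for $V_R$ obtained as a limit along even tori. Adding the inequalities which express the minimality of $\mu$ and of $\mu_R$ gives
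\begin{equation}\label{eq:tilt}
\sum_i\E_\mu\min\big((\nabla_i\phi(0))^2,R\big)\leq\sum_i\E_{\mu_R}\min\big((\nabla_i\phi(0))^2,R\big).
\end{equation}
On an even torus with potential $V_R$, apply \eqref{eq:chess} with the indicator of $\{|\nabla\phi(e)|>t\}$ in each of the $2^{d-1}$ cubes containing $e$. The probability of this event is at most $\P[\mathcal D]^{2^{d-1}/N^d}$, where $\mathcal D$ is the event that $|\nabla\phi|>t$ on every edge of $(N/2)^{d-1}$ parallel lines.

Choose a spanning tree containing $N-1$ edges of each of these lines. Discard the weights of all other edges, and the mass term at all vertices but one. With Lemma~\ref{lem:pressure}(i), this gives
\[
\P[\mathcal D]\leq\frac{C^{N^d}}m\Big(\int_{|x|>t}e^{-V}\Big)^{(N-1)(N/2)^{d-1}}.
\]
Letting $N\to\infty$, we find $\mu_R[|\nabla\phi(e)|>t]\leq C\int_{|x|>t}e^{-V}$. The right side of \eqref{eq:tilt} is thus bounded uniformly in $R$ and $m$, which proves the first estimate.

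For the second estimate, take $n:=\lceil m^{-3}\rceil$ and $a:=m^2|\Lambda_n|\geq1$. Let $\bar\phi$ be the average of $\phi$ over $\Lambda_n$, and let $\nu$ be the measure on $\Lambda_n$ with free boundary conditions. By Lemma~\ref{lem:pressure}(iii), the relative entropy of $\mu|_{\Lambda_n}$ with respect to $\nu$ is at most $|\Lambda_n|f^*+\ln Z_{\Lambda_n}\leq Cn^{d-1}/m$.

Under $\nu$ and given the gradient, $\bar\phi$ has weight $e^{-a\bar\phi^2}$ on a translate of $\K$. Therefore $\E_\nu e^{a\bar\phi^2/2}\leq Ce^{a/4}$. The entropy inequality gives
\[
\E_\mu\bar\phi^2\leq C+\frac C{m^3n}\leq C.
\]
Finally, $\E_\mu\bar\phi^2\geq c\,S(\{|k|_\infty\leq1/(n+1)\})$, and $n+1\leq3m^{-3}$.
\end{proof}

\subsection{A Harnack inequality for the spectral measure}\label{sec:layers}
We use the directions
\[
\alpha_1:=e_1,\qquad\alpha_{i+1}:=e_i-e_{i+1}\quad(1\leq i<d).
\]
Fix one of them, $\alpha$, and let $\theta$ be the reflection in $\alpha^\perp$. Put $L:=\alpha^\perp\cap\Z^d$. Let $v:=e_1$ if $\alpha=e_1$, and $v:=e_i$ if $\alpha=e_i-e_{i+1}$. Then $\Z^d=L\oplus\Z v$, and $w:=v+\theta v$ belongs to $L$. The \emph{layers} of a field $\sigma$ are $X_j:=(\sigma(z+jv))_{z\in L}$. Every edge lies in one layer or joins two consecutive layers.

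We write $\tau_t$ for translation by $t\alpha$ on the dual torus, and we set $q(k):=|e^{ik\cdot v}-e^{ik\cdot\theta v}|^2$.

\begin{lemma}\label{lem:harnack}
Let $\sigma=(\phi,\chi)$ be a square-integrable field whose law is invariant under translations and under $\theta$. Suppose that its layers form a Markov chain. Then the spectral measure $S$ of $\phi$ satisfies $qS\leq16\,\tau_tS$ for every $t\in\R$.
\end{lemma}

\begin{proof}
On the $L^2$ space of $X_0$, consider the contraction $Pg:=\E[g(X_1)\mid X_0]$ and the unitary shifts $U_z$, $z\in L$. These operators commute. Since $\theta$ fixes $L$ pointwise and $\theta v=w-v$, invariance under $\theta$ gives $P=U_wP^*$. In particular, $P$ is normal.

By the spectral theorem, there is a finite positive measure $\varrho$ on pairs $(\xi,y)$ such that
\[
\E[\phi(0)\phi(z+jv)]=\int\xi(z)\,y^j\,d\varrho\qquad(z\in L,\ j\geq0).
\]
Here $\xi$ is a character of $L$, and $y\in\mathbb C$ satisfies $|y|\leq1$ and $y=\xi(w)\bar y$.

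Identify $k$ with the pair $(\xi,u)$, where $\xi(z)=e^{ik\cdot z}$ and $u=e^{ik\cdot v}$. Comparing Fourier coefficients gives $S=\int\delta_\xi\otimes\omega_y\,d\varrho$. The measure $\omega_y$ on the unit circle has density $(1-|y|^2)/|u-y|^2$ if $|y|<1$, and equals $\delta_y$ if $|y|=1$. The translation $\tau_t$ fixes $\xi$ and rotates $u$.

The map $u\mapsto\xi(w)\bar u=e^{ik\cdot\theta v}$ is an isometry of the plane which fixes $y$. Hence $q\leq4|u-y|^2$. If $|y|=1$, this gives $q\,\omega_y=0$. If $|y|<1$, then for all $u,u'$ on the circle,
\[
q\,\frac{1-|y|^2}{|u-y|^2}\leq4(1-|y|^2)\leq16\,\frac{1-|y|^2}{|u'-y|^2}.
\]
Integrating with respect to $\varrho$ completes the proof.
\end{proof}

\subsection{Selection of an equilibrium state}
For $\alpha\in\Z^d$, define $Q_\alpha(k):=(\sum_i(\alpha\cdot e_i)\sin k_i)^2$.

\begin{proposition}\label{prop:select}
There is an equilibrium state, invariant under the symmetries of $\Z^d$, whose spectral measure satisfies
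\begin{equation}\label{eq:harnack}
Q_\alpha S\leq16\,\tau_tS\qquad\text{for all }\alpha\in\{\alpha_1,\dots,\alpha_d\}\text{ and }t\in\R,
\end{equation}
where $\tau_t$ is translation by $t\alpha$.
\end{proposition}

\begin{proof}
\emph{Step 1: auxiliary fields.} Let $J\geq1$. For a translation-invariant square-integrable field $\sigma=(\phi,\chi_1,\dots,\chi_J)$ with values in $\K\times\R^J$, define
\[
f_J(\sigma):=\E\Big[\sum_iV(\nabla_i\phi)+m^2\phi^2+\sum_{j=1}^J\Big(j\big(\chi_j-\tfrac1J\phi\big)^2+\sum_i(\nabla_i\chi_j)^2\Big)\Big]-s(\sigma),
\]
where the fields are evaluated at the origin. The on-site part of the energy is a positive definite quadratic form. By Section~\ref{sec:entropy}, $f_J$ has a minimizer. Since $f_J$ is affine, we can choose a minimizer $\sigma_J$ which is invariant under the symmetries of $\Z^d$.

We record two properties of an arbitrary minimizer, whose $\phi$-marginal has spectral measure $S$. First, the substitution $\chi_j\mapsto\chi_j+t\phi(\cdot+z)$ preserves entropy, by \eqref{eq:shear}. Differentiating the energy at $t=0$ gives
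\[
\E\big[\phi(z)\big((j-\Delta)\chi_j(0)-\tfrac jJ\phi(0)\big)\big]=0\qquad(z\in\Z^d).
\]
Inverting $j-\Delta$, we obtain
\begin{equation}\label{eq:cross}
\E[\phi(z)\chi_j(0)]=\frac jJ\int\frac{e^{ik\cdot z}}{j+\lambda(k)}\,S(dk).
\end{equation}

Second, for any competitor $\sigma$, put $\tilde\chi_j:=\chi_j-\frac jJ(j-\Delta)^{-1}\phi$. Completing the square and using \eqref{eq:shear} gives
\[
f_J(\sigma)\geq f(\phi)+\frac1{J^2}\sum_{j=1}^J\int\frac{j\lambda}{j+\lambda}\,dS+\Big(\sum_{j=1}^J\E\Big[j\tilde\chi_j^2+\sum_i(\nabla_i\tilde\chi_j)^2\Big]-s(\tilde\chi)\Big),
\]
with equality when $\tilde\chi$ is independent of $\phi$. The infimum of the last bracket over stationary fields $\tilde\chi$ is finite. The middle term lies between $0$ and $4d\,\E\phi(0)^2/J$. Comparing with a fixed equilibrium state $\mu_0$, we see that every minimizer satisfies
\begin{equation}\label{eq:almost}
f(\phi)\leq f^*+4d\,\E_{\mu_0}[\phi(0)^2]/J .
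\end{equation}

\emph{Step 2: Markov extension.} Fix $\alpha$, and use the notation of Section~\ref{sec:layers}. Let $\sigma_J'$ be the field whose layers form the stationary Markov chain with the same law of $(X_0,X_1)$ as $\sigma_J$. It is translation invariant. Its image under $\theta$ is a stationary Markov chain with the same two-layer law, so $\sigma'_J$ is also invariant under $\theta$. It has the same energy as $\sigma_J$, because each edge is contained in two consecutive layers.

Order $\Z^d$ first by $\alpha\cdot x$ and then lexicographically. By \eqref{eq:past} and the Markov property,
\[
s(\sigma_J')=\ent\big(\sigma(0)\mid X_{-1},\ \sigma(x)\text{ for }x\in L,\ x\prec0\big).
\]
The right side depends only on the two-layer law. It is at least $s(\sigma_J)$, since conditioning reduces entropy. Hence $\sigma_J'$ also minimizes $f_J$.

Let $S_J$ and $S_J'$ be the spectral measures of $\phi$ for these two minimizers. For $z\in L$, the left side of \eqref{eq:cross} depends only on the law of $X_0$. Therefore
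\begin{equation}\label{eq:same}
\int\frac{e^{ik\cdot z}}{j+\lambda(k)}\,(S_J-S_J')(dk)=0\qquad(z\in L,\ 1\leq j\leq J).
\end{equation}

\emph{Step 3: removing the auxiliary fields.} By \eqref{eq:almost}, we can let $J\to\infty$ along a subsequence on which the $\phi$-marginals of $\sigma_J$, and of $\sigma'_J$ for each of the $d$ directions, converge to equilibrium states. Let $S$ and $S'$ be the limiting spectral measures. Both are invariant under $\theta$. Lemma~\ref{lem:harnack} passes to the limit and gives $qS'\leq16\tau_tS'$.

The functions $(j+\lambda)^{-1}$, $j\geq1$, span a dense subspace of $C([0,4d])$. Indeed, the Stieltjes transform of an annihilating measure is analytic at infinity and vanishes at every positive integer, so it is zero. By \eqref{eq:same}, the measures $S$ and $S'$ therefore have the same image under the map $k\mapsto(\xi,\lambda(k))$, where $\xi$ is the restriction of $e^{ik\cdot{}}$ to $L$.

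For fixed $\xi$, the value of $\lambda$ determines $\operatorname{Re}u$ if $\alpha=e_1$. In the diagonal case it determines $\operatorname{Re}\big(u(1+\overline{\xi(w)})\big)$. Put $p(k):=|1+e^{ik\cdot w}|^2\leq4$. On the set $\{p>0\}$, the fibers of the map above are exactly the orbits $\{k,\theta k\}$. Invariance under $\theta$ now gives $pS=pS'$. Since $p$ is invariant under $\tau_t$,
\[
pq\,S=pq\,S'\leq16\,\tau_t(pS')=16\,\tau_t(pS)\leq64\,\tau_tS .
\]
Finally, $pq=16Q_\alpha$ if $\alpha=e_1$, and $pq=4Q_\alpha$ in the diagonal case. This proves \eqref{eq:harnack}.
\end{proof}

\begin{proposition}[Infrared bound]\label{prop:IR}
The state of Proposition~\ref{prop:select} satisfies, for $1\leq i\leq d$,
\[
\sin^2(k_i)\,S(dk)\leq32^d\,\E[(\nabla_1\phi(0))^2]\,dk .
\]
\end{proposition}

\begin{proof}
Let $\mathcal A_i$ be the average of the translations by $t\alpha_i$ over $t\in[0,2\pi]$, and set $\alpha_{d+1}:=e_d$. Multiply \eqref{eq:harnack} for $\alpha_i$ by $\tau_tQ_{\alpha_{i+1}}$ and average over $t$. This gives
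\[
(\mathcal A_iQ_{\alpha_{i+1}})\,Q_{\alpha_i}S\leq16\,\mathcal A_i(Q_{\alpha_{i+1}}S).
\]
Translation along $\alpha_i$ moves exactly one of the coordinates appearing in $Q_{\alpha_{i+1}}$, namely $k_i$. Hence $\mathcal A_iQ_{\alpha_{i+1}}\geq\frac12$. Iterating, we obtain
\[
Q_{e_1}S\leq32^d\,\mathcal A_1\cdots\mathcal A_d(Q_{e_d}S)=32^d\Big(\int\sin^2k_d\,dS\Big)dk,
\]
because $\alpha_1,\dots,\alpha_d$ is a basis of $\Z^d$. We conclude using $\sin^2k_d\leq2(1-\cos k_d)$ and the symmetry of $S$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:even}}

Consider the state of Proposition~\ref{prop:select}. We split the total mass of $S$, which equals $\E\phi(0)^2$, into three regions.
\begin{itemize}
\item The region $|k|_\infty\leq m^3/3$ has mass at most $C$, by Lemma~\ref{lem:apriori}.
\item The region $|k|_\infty>\pi/2$ has mass at most $\int\lambda\,dS\leq C$, by the same lemma.
\item On the remaining region, $S\leq C|k|^{-2}dk$ by Proposition~\ref{prop:IR}.
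\end{itemize}
Thus $\E\phi(0)^2$ is bounded by the right side of \eqref{eq:massive}.

Now let $\mu$ be any equilibrium state with mass $m$, and let $\mu'$ be the selected state with mass $m/2$. Adding the inequalities which express their minimality gives $\E_\mu\phi(0)^2\leq\E_{\mu'}\phi(0)^2$. So the bound holds for all equilibrium states. Lemma~\ref{lem:pressure}(ii) gives \eqref{eq:massive} along all admissible $N$.

Suppose that $d\geq3$, and let $\mu^m$ be a local limit of $\mu_{N,m}$ along even $N$. These states have bounded second moments, and $s(\mu^m)\geq-f^*\geq-C$. Along a sequence $m\to0$, they converge locally to a translation-invariant law $\mu^0$ with $\E\phi(0)^2\leq C$.

For a finite set $\Lambda$, let $\pi^m_\Lambda$ be the kernel which resamples the field in $\Lambda$ from the Gibbs distribution with mass $m\geq0$. Its normalizing constant is finite, and we set the kernel to zero where this constant vanishes. If $F$ is bounded and local, then so is $\pi_\Lambda^mF$. Hence $\mu^m(F)=\mu^m(\pi^m_\Lambda F)$, by local convergence from the torus.

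As $m\to0$, the functions $\pi^m_\Lambda F$ converge boundedly and pointwise to $\pi^0_\Lambda F$. On any finite set, the marginals of $\mu^m$ have bounded entropy relative to a fixed Gaussian product measure on $\K$, so their densities are uniformly integrable. We can therefore pass to the limit and obtain $\mu^0(F)=\mu^0(\pi^0_\Lambda F)$. These are the DLR equations of the massless model.\qed

\section{A potential with large fluctuations}\label{sec:counter}

\begin{proof}[Proof of Theorem~\ref{thm:counter}]
We pin $\phi(0)=0$, which does not change the law of the gradient. Fix $\eps$ with $\eps^{1/(d2^{d+2})}\leq1/20$, and let $N$ be large and even. For a set of edges $\Gamma$, define
\[
W(\Gamma):=\eps^{-|\Gamma|/d}\vol\big\{\psi:\ |\nabla\psi|\leq\eps/5\text{ on }\Gamma,\ |\nabla\psi|\leq1/5\text{ elsewhere}\big\},\qquad W_0:=W(\emptyset)\geq5^{-N^d}.
\]
Let $\Gamma(\phi)$ be the set of edges where $\nabla\phi>0$. The configurations with $\Gamma(\phi)=\Gamma$ form a convex set $K$, and $\vol K\leq\vol\frac12(K-K)$ by the Brunn--Minkowski inequality. Their total Boltzmann weight is therefore at most $W(\Gamma)$.

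Call a unit cube \emph{mixed} if it has edges both in $\Gamma$ and outside $\Gamma$, and let $M(\Gamma)$ be the number of mixed cubes.

\emph{Step 1: the cost of mixed cubes.} Apply \eqref{eq:chess} to the hammock measure of width $1/5$, sharing the weight of each edge equally among its $2^{d-1}$ cubes. This gives $W(\Gamma)\leq\prod_qW(\Gamma_q)^{1/N^d}$, where $\Gamma_q$ is obtained by reflecting $\Gamma\cap q$ throughout the torus. If $q$ is not mixed, scaling shows that $W(\Gamma_q)$ equals $W_0$ or $W_0/\eps$.

Suppose that $q$ is mixed, and let $n$ be the number of vertices touched by $\Gamma_q$. At least $(N/2)^d$ of them have degree less than $2d$, so $|\Gamma_q|\leq dn-\frac12(N/2)^d$. Each component of $\Gamma_q$ contains a full line of the torus, so a spanning forest has at least $n-N^{d-1}$ edges. Integrating along a spanning tree which contains this forest gives
\[
W(\Gamma_q)\leq\eps^{(N/2)^d/(2d)-N^{d-1}}\leq20^{-N^d}\leq4^{-N^d}W_0 .
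\]
We conclude that $W(\Gamma)\leq\eps^{-1}W_0\,4^{-M(\Gamma)}$.

\emph{Step 2: counting.} The gradient $\nabla\phi$ differs from $2\indc_{\Gamma(\phi)}-1$ by at most $1/5$ on each edge. Hence $\indc_{\Gamma(\phi)}$ has zero circulation around each plaquette, and it lifts to the gradient of an integer-valued function $h$ on $\{0,\dots,N\}^d$ with $h(0)=0$.

Reveal $h$ on the faces $\{x_1=0\}$ and $\{x_2=N\}$, for which there are at most $2^{CN^{d-1}}$ possibilities. Then reveal the other vertices in increasing order of $x_1-x_2$. When $x$ is reached, $h$ is known at $x-e_1$, $x-e_1+e_2$ and $x+e_2$. If the two edges joining these vertices have the same type, then $h(x)$ is forced. Otherwise there are two choices, and the plaquette lies in a mixed cube. Assigning each such plaquette to one of its cubes, we use each cube at most once, apart from $CN^{d-1}$ plaquettes on the boundary of the box. So at most $2^{CN^{d-1}+M}$ possible sets $\Gamma$ have $M(\Gamma)=M$.

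\emph{Step 3: a lower bound on the partition function $Z$.} Let $h_0(x)$ be the distance from $\sum_ix_i$ to $N\Z$, and let $\mathcal S:=\{h_0=0\}\cup\{h_0=N/2\}$. The set $\mathcal S$ has $2N^{d-1}$ vertices and separates a slab where $\nabla h_0=1$ from a slab where $\nabla h_0=-1$.

Let $K_0$ be the set of fields which vanish on $\mathcal S$ and satisfy $|\nabla\psi|\leq1/5$. The central section of a symmetric convex body is the largest among parallel sections, so $W_0\leq(dN)^{|\mathcal S|}\vol K_0$. Consider the fields
\[
\phi=h_0+(1-1/N)\,\beta\psi+\xi,
\]
where $\psi\in K_0$, the function $\beta$ equals $\eps$ in the first slab and $1$ in the second, and $\xi$ is supported in $\mathcal S\setminus\{0\}$ with $|\xi|\leq\eps/(5N)$. Each such field has Boltzmann weight $\eps^{-N^d/2}$. Their total volume is at least
\[
(1-1/N)^{N^d}\,\eps^{N^d/2}\,(\eps/(5N))^{|\mathcal S|}\vol K_0.
\]
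Hence $Z\geq W_0\exp(-CN^{d-1}\ln N)$.

\emph{Step 4: conclusion.} The three steps give $\P[M(\Gamma(\phi))=M]\leq2^{-M}\exp(CN^{d-1}\ln N)$, and therefore $\E M(\Gamma(\phi))\leq CN^{d-1}\ln N$. By translation invariance, a given cube is mixed with probability at most $C\ln N/N$.

Take $\ell:=\lfloor cN/\ln N\rfloor$ with $c$ small. With probability at least $\frac12$, none of the $\ell$ cubes $je_1+\{0,1\}^d$, $0\leq j<\ell$, is mixed. Consecutive cubes share an edge, so all their edges then have the same type, and $|\phi(\ell e_1)-\phi(0)|\geq4\ell/5$. Returning to the normalization with zero sum, we obtain
\[
4\var_{\mu_N}[\phi(0)]\geq\E\big[(\phi(\ell e_1)-\phi(0))^2\big]\geq c\,\ell^2.\qedhere
\]
\end{proof}

\end{document}
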